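# Every Landau solution is isolated

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a steady Navier–Stokes flow in $\mathbb R^3\setminus\{0\}$ that is close, in the norm $\sup|x||u(x)|$, to a Landau solution of any strength is itself a Landau solution. No symmetry or self-similarity is assumed. This settles the bifurcation problem for Landau solutions, which is the local form of a conjecture of Šverák. We also identify the leading term of point singularities and far fields near arbitrarily large Landau solutions, even in the presence of an arbitrarily large magnetic field. The main new tool is a sum-of-squares identity for the linearized equations.

## 1. The problem and the results

Consider the steady Navier–Stokes equations
$$-\Delta u+u\cdot\nabla u+\nabla q=0,\qquad \operatorname{div}u=0. \tag{NS}$$
Write $\|v\|_{j,\Omega}=\operatorname{ess\,sup}_{\Omega}|x|^j|v(x)|$, and omit $\Omega$ when $\Omega=\mathbb R^3\setminus\{0\}$. Let $X$ be the Banach space of vector fields with $\|v\|_1<\infty$.

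For $\beta\in\mathbb R^3$ with $|\beta|<1$, put
$$\varepsilon=1-|\beta|^2,\quad k=\frac{\varepsilon}{1-\beta\cdot x/|x|},\quad F=\frac{2k^2}{\varepsilon},\quad U=(F-2)\frac{x}{|x|^2}+\nabla\log F. \tag{1}$$
These are the Landau solutions. They solve (NS) in $\mathbb R^3$ with the point force $b\delta_0$ on the right side, where
$$b=16\pi\beta\sum_{j\ge0}\Big(\frac43-\frac1{2j+3}\Big)|\beta|^{2j}.$$
This is the classical formula [T, §8.2], expanded in $|\beta|=1/a$. The coefficients are positive and the series diverges at $|\beta|=1$. Hence $\beta\mapsto b$ is a diffeomorphism onto $\mathbb R^3$. We write $U=U^b$. The map $b\mapsto U^b\in X$ is smooth, and $U^0=0$.

Šverák [S] conjectured that every solution $u\in X$ of (NS) in $\mathbb R^3\setminus\{0\}$ is a Landau solution. The *bifurcation problem* asks whether other solutions can branch off the Landau family. It was studied by Kwon and Tsai [KT], and is recorded as an open sub-conjecture by Shi and Zhang [SZ, §1.1].

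### Previously known results

* Šverák [S] proved the conjecture for $(-1)$-homogeneous solutions.
* Korolev–Šverák [KS] and Miura–Tsai [MT] proved it for **small** $\|u\|_1$. They also obtained Landau asymptotics of small solutions, at infinity and at a point singularity respectively. Jia–Šverák [JS] found the next far-field term, again for small solutions.
* For **axisymmetric, discretely self-similar** perturbations, Kwon–Tsai [KT] proved that swirl does not help bifurcation. They gave numerical evidence against bifurcation in this class for $a\ge1.01$.
* Shi–Zhang [SZ] determined the **$(-1)$-homogeneous** kernel of the linearization at every $U^b$. For $\|u\|_1\le M$, they proved rigidity of rotated self-similar solutions with small or large rotation, and of (rotated) discretely self-similar solutions with scaling factor close to $1$.
* Zhang–Wang–Wang [ZWW] extended [MT] to magnetohydrodynamics (MHD). They allow a large magnetic field, but require a small velocity and a vanishing-flux condition. Zhang [Z] treated a class of axisymmetric homogeneous MHD flows.

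In dimensions $n\ge4$, all solutions with $|u|\le C/|x|$ vanish [BGLWX].

### New results

**Theorem 1 (no bifurcation).** For every $b_0\in\mathbb R^3$ there is $\eta>0$ such that every solution of (NS) in $\mathbb R^3\setminus\{0\}$ with $\|u-U^{b_0}\|_1\le\eta$ is a Landau solution.

In particular, no discretely self-similar or rotated self-similar solutions bifurcate from any Landau solution, whatever the scaling factor or rotation rate.

Theorem 1 is a special case of a result for the MHD system
$$-\Delta u+\operatorname{div}(u\otimes u-B\otimes B)+\nabla q=0,\quad -\Delta B=\operatorname{curl}(u\times B),\quad \operatorname{div}u=\operatorname{div}B=0. \tag{MHD}$$
Throughout, solutions are locally bounded and satisfy the equations in the sense of distributions.

Let $\Omega=\{r_1<|x|<r_2\}$, where $0\le r_1<r_2\le\infty$. Call a field $Y\in C_c^\infty(\mathbb R^3)$ *admissible* if $\operatorname{div}Y=0$ and $\operatorname{supp}\nabla Y\subset\Omega$. Every value $Y(0)=c$ occurs: take $Y=\frac12\operatorname{curl}(\chi(|x|)\,c\times x)$ with a cutoff $\chi$. The *momentum flux* $b$ of a solution in $\Omega$ is defined by
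$$b\cdot Y(0)=-\int\big[u\cdot\Delta Y+(u\otimes u-B\otimes B):\nabla Y\big]\qquad(Y\text{ admissible}). \tag{2}$$
The right side vanishes when $Y(0)=0$, so $b$ is well defined. It is invariant under the dilations $(u,B)\mapsto \ell\,(u,B)(\ell x)$. The flux of $(U^b,0)$ is $b$.

**Theorem 2.** For every $b_0\in\mathbb R^3$ there are $\eta,\alpha>0$ with the following property. Let $(u,B)$ solve (MHD) in $\Omega$, with momentum flux $b$, and suppose that
$$\|u-U^{b_0}\|_{1,\Omega}\le\eta,\qquad \|B\|_{1,\Omega}<\infty .$$

1. If $\Omega=\mathbb R^3\setminus\{0\}$, then $u=U^b$ and $B=0$.
2. If $\Omega=\{0<|x|<1\}$, then $|u-U^b|+|B|\le C|x|^{-1+\alpha}$.
3. If $\Omega=\{|x|>1\}$, then $|u-U^b|+|B|\le C|x|^{-1-\alpha}$.

Here $C$ depends only on $b_0$ and $\|B\|_{1,\Omega}$.

**Theorem 3 (perturbing a large point force).** For every $b$ there are $\eta,C>0$ such that, for every tensor field $H$ with $\|H\|_2\le\eta$, the problem
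$$-\Delta u+\operatorname{div}(u\otimes u)+\nabla q=b\delta_0+\operatorname{div}H,\qquad\operatorname{div}u=0\quad\text{in }\mathbb R^3$$
has exactly one solution with $\|u-U^b\|_1\le C\eta$. It satisfies $\|u-U^b\|_1\le C\|H\|_2$.

We do not exclude solutions far from the Landau family, so the global conjecture remains open. Our $\eta$ and $\alpha$ are not explicit. For small solutions, the papers cited above give explicit rates.

### The method

We use the key idea of [ZWW], which builds on [MT]. A field of critical size that solves a *linear* equation with *no point source* is in fact subcritical, however large it is. One applies this to $B$, rescales until $B$ is small, and then applies it to $u-U^b$.

In [ZWW] and [MT], this principle comes from a contraction argument and needs a small drift. We prove it for every drift near a Landau solution (Section 5). For this we must exclude modes of homogeneity $-1+i\tau$ for all real $\tau\ne0$ and all $b$. Identity (16) does so for the velocity, and Section 4 does so for the magnetic field. The conformal metric that we use comes from [S].

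## 2. Identities on the sphere

Fix $\beta$, and regard $k$ and $F$ as functions on $S^2$. Let $g_0$ be the standard metric, and set
$$\mu=\varepsilon/k^2=2/F,\qquad g=\mu^{-1}g_0 .$$
Rotate so that $\beta=|\beta|e_3$. Let $z=x_3/|x|$ and $t=(z-|\beta|)/(1-|\beta|z)$, and let $\theta$ be the azimuth. Then
$$g=\frac{dt^2}{1-t^2}+(1-t^2)\,d\theta^2,\qquad k=1+|\beta|t .$$
So $g$ is a round metric of curvature $1$. **In Sections 2–4, all operations and integrals on $S^2$ refer to $g$ unless they carry the subscript $0$.** We identify vectors and 1-forms using $g$. With $n=\nabla\log k$, we have
$$\nabla^2k=(1-k)g,\quad |\nabla k|^2=2k-k^2-\varepsilon,\quad \nabla\mu=-2\mu n,\quad \operatorname{div}n=\mu-1. \tag{3}$$

Let $*$ be the Hodge star on 1-forms, that is, rotation by $\pi/2$. It is the same for $g$ and $g_0$. We have $\operatorname{curl}(*w)=\operatorname{div}w$ and $\operatorname{curl}(hw)=h\operatorname{curl}w+\langle *\nabla h,w\rangle$. Inner products are extended bilinearly to complex fields, and $|w|^2=\langle w,\bar w\rangle$.

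For a smooth 1-form $w$, define
$$\delta=\operatorname{div}w,\quad \zeta=\operatorname{curl}w,\quad P=\langle n,w\rangle,\quad R=\langle *n,w\rangle,\quad p=kP,\quad r=kR .$$
Let $E$ and $S$ be the trace-free symmetric parts of $\nabla w$ and $n\otimes w$. For a tangent vector $T$,
$$\nabla_Tw=ET+\tfrac12\delta\,T+\tfrac12\zeta\,{*T}. \tag{4}$$
Also $2|S|^2=|n|^2|w|^2=|P|^2+|R|^2$ and $\langle\bar E,S\rangle=\bar E(n,w)$.

**Lemma 4.** For real $w$ and any smooth function $h=h(k)$,
$$\int h(\delta p-\zeta r)=-\frac12\int h'(p^2-r^2), \tag{5}$$
$$\int \big[h(\delta^2+\zeta^2)+2h'(\delta p+\zeta r)\big]=\int\big[2h|E|^2+(2h-\Delta h)|w|^2\big], \tag{6}$$
$$2\int k(\delta\,\Delta p-\zeta\,\Delta r)=\int(\varepsilon-k^2)(\delta^2-\zeta^2). \tag{7}$$
For complex $w$,
$$\int\big[\delta\bar P+\zeta\bar R+2\bar E(n,w)\big]=\int(1-\mu)|w|^2. \tag{8}$$

*Proof.* From $\nabla_ww=\frac12\nabla|w|^2+\zeta\,{*w}$ and (3),
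$$\operatorname{div}\big(pw-\tfrac12|w|^2\nabla k\big)=\delta p-\zeta r .$$
Multiply by $h$, integrate, and use $p^2+r^2=|\nabla k|^2|w|^2$. This gives (5).

Since the curvature is $1$,
$$2\operatorname{div}(\nabla_ww-\delta w)=2|E|^2-\delta^2-\zeta^2+2|w|^2.$$
The integral of $h$ times the left side is $\int[|w|^2\Delta h+2h'(\delta p+\zeta r)]$. This gives (6).

By (3), (4) and $*E*=E$, we have $\nabla p-*\nabla r=\delta\nabla k-\zeta\,{*\nabla k}$. Taking the divergence and the curl gives
$$\Delta p=\operatorname{div}(\delta\nabla k)-\langle\nabla\zeta,*\nabla k\rangle,\qquad \Delta r=\operatorname{div}(\zeta\nabla k)+\langle\nabla\delta,*\nabla k\rangle .$$
Now $\int k\langle\nabla(\delta\zeta),*\nabla k\rangle=0$, and
$$2\int k\delta\operatorname{div}(\delta\nabla k)=\int(k\Delta k-|\nabla k|^2)\delta^2=\int(\varepsilon-k^2)\delta^2 .$$
The same holds for $\zeta$, and (7) follows.

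Finally, let $I$ be the integrand on the left of (8). By (3) and (4),
$$\operatorname{div}(|w|^2n)=(\mu-1)|w|^2+\operatorname{Re}I,\qquad 2\operatorname{Im}\operatorname{div}(\bar Pw)=\operatorname{Im}I .$$
Integrating gives (8). ∎

Taking $h=1/k$ in (5) and $h=1$ in (6), we obtain
$$\int(\delta P-\zeta R)=\frac12\int(P^2-R^2),\qquad \int(\delta^2+\zeta^2)=2\int(|E|^2+|w|^2). \tag{9}$$

## 3. The linearized Navier–Stokes equations

**Proposition 5.** Let $b\in\mathbb R^3$ and $\tau\in\mathbb R$. Let $W$ be a smooth complex field on $\mathbb R^3\setminus\{0\}$, homogeneous of degree $-1+i\tau$, with
$$-\Delta W+U^b\cdot\nabla W+W\cdot\nabla U^b+\nabla q=0,\qquad\operatorname{div}W=0 .$$
If $\tau\ne0$, then $W=0$. If $\tau=0$, then $W$ is a linear combination of the fields $\partial_{b_i}U^b$.

The case $\tau=0$ is due to Shi and Zhang [SZ]. Our argument covers both cases.

*Proof.* **Step 1: the equations on the sphere.** Let $s=\log|x|$. Write a velocity field $u$ as the 1-form $f\,ds+v$, with $v$ tangential, and write $q+|u|^2/2=e^{-2s}\Phi$. Let $d$ be the differential on $S^2$, and put $\xi=df-\partial_sv$ and $\zeta_0=\operatorname{curl}_0v$. The vorticity 2-form is $-ds\wedge\xi+\zeta_0\,\mathrm{vol}_0$.

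Incompressibility and the two components of $\operatorname{curl}\operatorname{curl}u+(\operatorname{curl}u)\times u+\nabla(e^{-2s}\Phi)=0$ read
$$\begin{aligned}
&\operatorname{div}_0v+f+\partial_sf=0,\\
&-\operatorname{div}_0\xi+\langle v,\xi\rangle_0+\partial_s\Phi-2\Phi=0,\\
&\partial_s\xi-(1+f)\xi-*(d\zeta_0-\zeta_0v)+d\Phi=0 .
\end{aligned}$$
An equivalent system is derived in [SZ, §2]. The Landau solution has $f=F-2$, $v=2n$, $\xi=dF$ and $\zeta_0=0$.

Put
$$\lambda=i\tau,\qquad \Lambda=\lambda(1+\lambda)=\lambda-\tau^2,\qquad \kappa=(1+\lambda)(2-\lambda)=2+\tau^2+\lambda .$$
From now on, write $W$ as the 1-form $e^{\lambda s}(f\,ds+w)$, and use the notation of Section 2 for this $w$. Since $\nabla q$ is homogeneous of degree $\lambda-3$, we may take $q$ homogeneous of degree $\lambda-2$. The variation of $\Phi$ is then $e^{\lambda s}\phi$, with $\phi$ a function on $S^2$.

The operations $\operatorname{div}_0$, $\operatorname{curl}_0$ and $\langle\cdot,\cdot\rangle_0$ on 1-forms are $\mu^{-1}$ times their $g$-versions. So, with $\xi=df-\lambda w$, the linearized equations are
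$$\begin{aligned}
&(1+\lambda)f=-\delta/\mu,\\
&-\operatorname{div}(\mu\xi)+4P+(\lambda-2)\mu^2\phi=0,\\
&(1+\lambda-F)\xi-f\,dF-\mu^{-1}{*d\zeta}+d\phi=0 .
\end{aligned}\tag{10}$$
Set
$$\pi=\phi+(1+\lambda-F)f,\qquad D=\delta-2P,\qquad Z=\zeta+2R .$$
Then $\operatorname{div}(\mu w)=\mu D$ and $\operatorname{curl}(k^2w)=k^2Z$. The third equation in (10) becomes
$$\mu\,d\pi+(2\lambda-\Lambda\mu)w-*d\zeta=0. \tag{11}$$
Multiply the second equation by $1+\lambda$, and eliminate $f$ using the first:
$$\operatorname{div}(\nabla\delta+2\delta n)+4\delta+4P+(\Lambda\mu-2\lambda)D-\kappa\mu(\delta+\mu\pi)=0. \tag{12}$$
Multiply (11) by $k^2$ and take the curl:
$$\operatorname{div}(k^2\nabla\zeta)-2\lambda k^2Z+\varepsilon\Lambda\zeta=0. \tag{13}$$
Pair (11) with $\bar w$ and integrate:
$$\int\mu\pi\bar D=\int\big[|\zeta|^2+(2\lambda-\Lambda\mu)|w|^2\big]. \tag{14}$$

**Step 2: the multipliers.** Multiply (12) by $-k^2\bar D$ and (13) by $-\bar Z$. Add, integrate, and take real parts. The terms $2\lambda k^2(|D|^2+|Z|^2)$ disappear because $\lambda$ is imaginary. Eliminate $\pi$ by (14), and use
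$$\operatorname{Re}\big[\kappa(2\lambda-\Lambda\mu)\big]=-2\tau^2+(3\tau^2+\tau^4)\mu .$$
The result is
$$A_0+\varepsilon A_1+\varepsilon\tau^2A_2+\varepsilon\tau^4\int\mu|w|^2=0, \tag{15}$$
where
$$\begin{aligned}
A_0&=\operatorname{Re}\int\Big[-k^2\big(\operatorname{div}(\nabla\delta+2\delta n)+4\delta+4P-2\mu\delta\big)\bar D-\operatorname{div}(k^2\nabla\zeta)\bar Z+2\varepsilon|\zeta|^2\Big],\\
A_1&=-2\operatorname{Re}\Big[\lambda\int(\delta\bar P+\zeta\bar R)\Big],\\
A_2&=\operatorname{Re}\int\big[|D|^2+\delta\bar D+|\zeta|^2+\zeta\bar Z+(3\mu-2)|w|^2\big].
\end{aligned}$$
We evaluate these quadratic forms for an arbitrary 1-form $w$. Each of $A_0$ and $A_2$ is the sum of its values on $\operatorname{Re}w$ and $\operatorname{Im}w$, so we may compute them for real $w$.

**Step 3: the form $A_0$.** Let
$$L\psi=k^{-1}\operatorname{div}(k^2\nabla\psi)=\Delta(k\psi)+2(k-1)\psi .$$
Since $\operatorname{div}n=\mu-1$,
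$$\begin{aligned}
A_0&=\int\big[-(L\delta+2k\delta+4p)(k\delta-2p)-(L\zeta)(k\zeta+2r)+2\varepsilon\zeta^2\big]\\
&=\int\big[k^2|\nabla\delta|^2+k^2|\nabla\zeta|^2+2(pL\delta-rL\zeta)-2k^2\delta^2+8p^2+2\varepsilon\zeta^2\big].
\end{aligned}$$
By (7), and by (5) with $h=k-1$,
$$2\int(pL\delta-rL\zeta)=\int\big[(\varepsilon-k^2)(\delta^2-\zeta^2)-2(p^2-r^2)\big].$$
Integration by parts also gives
$$\int k^2|\nabla\delta+2w|^2=\int\big[k^2|\nabla\delta|^2-4k^2\delta^2-8k\delta p+4k^2|w|^2\big].$$
Therefore
$$\begin{aligned}
A_0-\int k^2\big(|\nabla\delta+2w|^2+|\nabla\zeta|^2\big)
&=\int\big[(\varepsilon+k^2)(\delta^2+\zeta^2)+8k\delta p+6p^2+2r^2-4k^2|w|^2\big]\\
&=\int\big[(\varepsilon+k^2)(\delta^2+\zeta^2)+4k(\delta p+\zeta r)+4(|\nabla k|^2-k^2)|w|^2\big].
\end{aligned}$$
The last step uses (5) with $h=k$.

Now apply (6) with $h=\varepsilon+k^2$. By (3), $2h-\Delta h=4(k^2-|\nabla k|^2)$, so the terms in $|w|^2$ cancel. Thus
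$$A_0=\int\Big[k^2\big(|\nabla\delta+2w|^2+|\nabla\zeta|^2\big)+2(k^2+\varepsilon)|E|^2\Big].$$

**Step 4: the forms $A_2$ and $A_1$.** Expanding,
$$A_2=\int\big[2(\delta^2+\zeta^2)-2(\delta P+\zeta R)-4(\delta P-\zeta R)+4P^2+(3\mu-2)|w|^2\big].$$
The two identities in (9) turn this into
$$A_2=\int\big[2|E|^2+|\delta-P|^2+|\zeta-R|^2+2|S|^2+3\mu|w|^2\big].$$
For complex $w$, (8) gives $A_1=4\operatorname{Re}\int\langle\bar E,\lambda S\rangle$. This completes a square with the term $2\varepsilon|E|^2$ of $A_0$ and the term $2|S|^2$ of $A_2$. So (15) becomes
$$\boxed{\begin{aligned}
0={}&\int k^2\big(|\nabla\delta+2w|^2+|\nabla\zeta|^2+2|E|^2\big)+2\varepsilon\int|E+i\tau S|^2\\
&+\varepsilon\tau^2\int\big[2|E|^2+|\delta-P|^2+|\zeta-R|^2+(3+\tau^2)\mu|w|^2\big].
\end{aligned}}\tag{16}$$

**Step 5: conclusion.** If $\tau\ne0$, then (16) forces $w=0$, and (10) gives $f=0$.

If $\tau=0$, then $w=-\frac12\nabla\delta$ and $f=-\delta/\mu$. So $W$ is determined by $\delta$, which solves $\Delta\delta+2\delta=0$. Hence the solution space has dimension at most $3$. The three fields $\partial_{b_i}U^b$ belong to it. They are independent, since they solve the linearized equations in $\mathbb R^3$ with the point forces $e_i\delta_0$. ∎

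## 4. The induction equation

This section is needed only when $B\neq0$.

**Proposition 6.** Let $b\in\mathbb R^3$ and $\tau\in\mathbb R$. Let $W$ be smooth and divergence free on $\mathbb R^3\setminus\{0\}$, and homogeneous of degree $-1+i\tau$. If $-\Delta W=\operatorname{curl}(U^b\times W)$, then $W=0$.

*Proof.* Write $W$ as $e^{\lambda s}(F\gamma\,ds+w)$, with $\lambda=i\tau$. The field $\operatorname{curl}W-U^b\times W$ is curl free and homogeneous of degree $\lambda-2$. So it equals $\nabla(|x|^{\lambda-1}\chi)$ for a function $\chi$ on $S^2$. The tangential and radial parts of this equality, and incompressibility, give
$$\big((\lambda+2)\mu-2\big)w=2\,d\gamma-\mu\,{*d\chi},\qquad \zeta-2R=(\lambda-1)\mu\chi,\qquad \delta=-2(1+\lambda)\gamma. \tag{17}$$
It suffices to show that $w=0$.

Pair the first equation with $\bar w$, and use $\operatorname{curl}(\mu w)=\mu(\zeta-2R)$. This gives
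$$\int\big((\lambda+2)\mu-2\big)|w|^2=4(1+\bar\lambda)\int|\gamma|^2+(\bar\lambda-1)\int\mu^2|\chi|^2 .$$
The imaginary part is $\tau\int(\mu|w|^2+4|\gamma|^2+\mu^2|\chi|^2)=0$. This settles the case $\tau\ne0$.

Let $\tau=0$. We may take $W$ real. Pairing the first equation of (17) with any real 1-form $w'$ gives
$$Q(w,w'):=\int\big[\delta\delta'+2(1-\mu)\langle w,w'\rangle-(\zeta-2R)(\zeta'-2R')\big]=0,$$
where primed quantities belong to $w'$. Solve $\operatorname{div}(\mu^{-1}\nabla\psi)=\delta$ on $S^2$, and put $w_+=\mu^{-1}\nabla\psi$ and $w_-=w-w_+$. Since $Q$ is symmetric, the choice $w'=w_+-w_-$ gives
$$Q(w_+,w_+)=Q(w_-,w_-).$$

For the field $w_+$ we have $\zeta=2R$. For this field, (8) and (9) give
$$\int\delta^2=\int\big[2|E|^2+2|w_+|^2-4R^2\big],\qquad 2\int(1-\mu)|w_+|^2=\int\big[P^2+7R^2+4\langle E,S\rangle\big].$$
Hence
$$Q(w_+,w_+)=2\int\big[|E+S|^2+R^2+|w_+|^2\big].$$

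For the field $w_-$ we have $\delta=0$. For this field, (9) gives
$$Q(w_-,w_-)=-2\int\big[|E|^2+P^2+R^2+\mu|w_-|^2\big].$$
The two values are equal, so both vanish. Thus $w_+=w_-=0$. ∎

## 5. No point source implies subcritical decay

Let $\Omega=\{r_1<|x|<r_2\}$. Let $V$, $W$, $H$ be locally bounded in $\Omega$, with $\operatorname{div}W=0$. We consider two types of linear equation.

* $W$ is of **type A** if, for every admissible $Y$,
$$\int\big[W\cdot\Delta Y+(V\otimes W+W\otimes V-H):\nabla Y\big]=0 .$$
This says that $-\Delta W+\operatorname{div}(V\otimes W+W\otimes V)+\nabla q=\operatorname{div}H$ in $\Omega$, with zero momentum flux.
* $W$ is of **type B** if $-\Delta W=\operatorname{curl}(V\times W)$ in $\Omega$. In this case we set $H=0$.

We use the following interior Stokes estimate ([ST]; see also [T, Ch. 2]). Suppose that $W$ is a divergence-free distributional solution of $-\Delta W+\nabla q=\operatorname{div}G$ in a ball $K$. Then, for a smaller concentric ball $K'$ and $1<m<\infty$,
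$$\|\nabla W\|_{L^m(K')}\le C\big(\|G\|_{L^m(K)}+\|W\|_{L^1(K)}\big).$$
Consequently, solutions of either type with locally uniform bounds on $V,W,H$ are precompact under locally uniform convergence. They are smooth when $V$ and $H$ are smooth.

**Lemma 7.** Let $W\in X$ be of type A or B in $\mathbb R^3\setminus\{0\}$, with $V=U^b$ and $H=0$. Then $W=0$.

*Proof.* We localize in frequency, as in Beurling's theorem on the spectrum of a bounded function. Put $W_s(x)=e^sW(e^sx)$. For each $x$, the function $s\mapsto W_s(x)$ is bounded. Suppose that, for some $x$, the support of its Fourier transform contains a point $\tau\ne0$.

Choose Schwartz functions $\varphi_j$ with $\operatorname{supp}\hat\varphi_j\subset(\tau-1/j,\tau+1/j)$ such that
$$W^j:=\int\varphi_j(-s)\,W_s\,ds\ne0 .$$
Each $W^j$ is a complex solution in $X$ of the same type. After multiplying by a constant and dilating, we may assume that $\|W^j\|_1=1$ and $\sup_{|x|=1}|W^j|\ge\frac12$. Bernstein's inequality gives
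$$\|\partial_s(e^{-i\tau s}W^j_s)\|_1\le1/j .$$
A subsequence therefore converges locally uniformly to a nonzero solution that is homogeneous of degree $-1+i\tau$. This contradicts Proposition 5 or 6.

So all these Fourier transforms are supported at $0$. A bounded function with this property is constant. Hence $W$ is homogeneous of degree $-1$.

For type B, Proposition 6 gives $W=0$. For type A, Proposition 5 gives $W=\sum c_i\partial_{b_i}U^b$. Differentiating (2) in $b$ shows that this field has momentum flux $c$. Hence $c=0$. ∎

The next lemma replaces the contraction estimate of [ZWW]. It is proved by compactness, in the manner of L. Simon's three-annulus lemma. Let $\mathcal A_N=\{e^{-N}<|x|<e^N\}$.

**Lemma 8.** For every $b_0$ there is an integer $N\ge2$ with the following property. If $W$ is bounded and of type A or B in $\mathcal A_N$, and $\|V-U^{b_0}\|_{1,\mathcal A_N}\le1/N$, then
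$$\|W\|_{1,\mathcal A_1}\le\tfrac12\|W\|_{1,\mathcal A_N}+N\|H\|_{2,\mathcal A_N}.$$

*Proof.* Otherwise there is a counterexample $(V_N,W_N,H_N)$ for every $N$. Normalize it so that $\|W_N\|_{1,\mathcal A_N}=1$. Then $\|W_N\|_{1,\mathcal A_1}>\frac12$ and $\|H_N\|_{2,\mathcal A_N}\le1/N$.

A subsequence of one fixed type converges locally uniformly in $\mathbb R^3\setminus\{0\}$ to a nonzero $W\in X$. Each fixed test field is allowed for all large $N$, so the equation passes to the limit with $V=U^{b_0}$ and $H=0$. This contradicts Lemma 7. ∎

The lemma is invariant under dilation, so it applies on every dilate of $\mathcal A_N$ contained in $\Omega$. Suppose that $W$ is of type A or B in $\Omega$, that $\|W\|_{1,\Omega}<\infty$, and that $\|V-U^{b_0}\|_{1,\Omega}\le1/N$.

If $\Omega=\mathbb R^3\setminus\{0\}$, taking the supremum over all dilates gives
$$\|W\|_1\le2N\|H\|_2. \tag{18}$$
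If $\Omega$ is the punctured unit ball or the exterior of the unit ball, put $\Omega_j=\{x\in\Omega:\ |\log|x||>jN\}$. Then
$$\|W\|_{1,\Omega_{j+1}}\le\tfrac12\|W\|_{1,\Omega_j}+N\|H\|_{2,\Omega_j}\qquad(j\ge0). \tag{19}$$

## 6. Proofs of the theorems

**Proof of Theorems 1 and 2.** Take $N$ from Lemma 8, set $\alpha=(\log2)/N$, and let $\eta\le1/N$. We decrease $\eta$ once more below, depending only on $b_0$.

*The magnetic field.* The field $B$ is of type B with $V=u$. In case 1, (18) gives $B=0$. In cases 2 and 3, (19) gives
$$\|B\|_{1,\Omega_j}\le2^{-j}\|B\|_{1,\Omega}. \tag{20}$$
This is the required estimate for $B$.

*Rescaling.* In cases 2 and 3, choose $j_0$ with $4^{-j_0}\|B\|_{1,\Omega}^2\le\eta$. Restrict the solution to $\Omega_{j_0}$, and dilate this set back to $\Omega$. The flux and the hypothesis on $u$ are preserved. So in all three cases we may assume that $\|B\|_{1,\Omega}^2\le\eta$.

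*The velocity.* Compare (2) for $(u,B)$ and for $(U^{b_0},0)$, using three fixed admissible fields with $Y(0)=e_i$. This gives $|b-b_0|\le C_1\eta$. Hence $\|U^b-U^{b_0}\|_1\le C_2\eta$. The constants $C_1$ and $C_2$ depend only on $b_0$. We require $(1+C_2)\eta\le1/N$.

Put
$$W=u-U^b,\qquad V=\tfrac12(u+U^b),\qquad H=B\otimes B .$$
Then $\|V-U^{b_0}\|_{1,\Omega}\le1/N$, and $u\otimes u-U^b\otimes U^b=V\otimes W+W\otimes V$. The solutions $(u,B)$ and $(U^b,0)$ have the same flux. Subtracting their identities (2) therefore shows that $W$ is of type A.

In case 1, $H=0$, and (18) gives $u=U^b$. This also proves Theorem 1.

In cases 2 and 3, (19) and (20) give
$$\|W\|_{1,\Omega_{j+1}}\le\tfrac12\|W\|_{1,\Omega_j}+N\eta\,4^{-j}.$$
Multiplying by $2^{j+1}$ and summing, we get
$$\|W\|_{1,\Omega_j}\le2^{-j}\big(\|W\|_{1,\Omega}+4N\eta\big).$$
This is the required estimate for the rescaled solution. Undoing the dilation changes the constant by a factor depending only on $j_0$. On the discarded annulus we have $|x||W|\le(1+C_2)\eta$, so the estimate holds there too, after enlarging $C$. ∎

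**Proof of Theorem 3.** Let $\mathcal GH$ be the solution of the Stokes system in $\mathbb R^3$ with force $\operatorname{div}H$, obtained by convolution with the gradient of the Stokes fundamental solution. The kernel is $O(|x|^{-2})$, and
$$\int|x-y|^{-2}|y|^{-2}\,dy=C|x|^{-1}.$$
Hence $\|\mathcal GH\|_1\le C\|H\|_2$. By the Liouville theorem for the Stokes system, $\mathcal GH$ is the only solution in $X$.

Put $T_bW=\mathcal G(U^b\otimes W+W\otimes U^b)$. With $u=U^b+W$, the problem is equivalent to
$$(I+T_b)W+\mathcal G(W\otimes W)=\mathcal GH\quad\text{in }X. \tag{21}$$

Suppose that $(I+T_b)W=G$. Then $W-G=-T_bW$ is of type A, with drift $U^b$ and tensor $-(U^b\otimes G+G\otimes U^b)$. By (18), $\|W\|_1\le C_b\|G\|_1$.

So $I+T_b$ is bounded below for every $b$. The map $b\mapsto T_b$ is norm continuous, so the lower bound is uniform on compact sets. Since $T_0=0$, the method of continuity shows that $I+T_b$ is invertible for every $b$. The inverse function theorem, applied to (21) at $W=0$, completes the proof. ∎

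## References

[BGLWX] J. Bang, C. Gui, H. Liu, Y. Wang, C. Xie, *Rigidity of steady solutions to the Navier–Stokes equations in high dimensions and its applications*, arXiv:2306.05184.

[JS] H. Jia, V. Šverák, 2026 work on refined asymptotics near small Landau solutions, as described in [SZ, §1.2].

[KS] A. Korolev, V. Šverák, *On the large-distance asymptotics of steady state solutions of the Navier–Stokes equations in 3D exterior domains*, Ann. Inst. H. Poincaré C 28 (2011); arXiv:0711.0560.

[KT] H. Kwon, T.-P. Tsai, *On bifurcation of self-similar solutions of the stationary Navier–Stokes equations*, arXiv:2011.02800.

[MT] H. Miura, T.-P. Tsai, *Point singularities of 3D stationary Navier–Stokes flows*, J. Math. Fluid Mech. 14 (2012); arXiv:0810.2004.

[S] V. Šverák, *On Landau's solutions of the Navier–Stokes equations*, J. Math. Sci. 179 (2011); arXiv:math/0604550.

[ST] V. Šverák, T.-P. Tsai, *On the spatial decay of 3-D steady-state Navier–Stokes flows*, Comm. Partial Differential Equations 25 (2000).

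[SZ] Y. Shi, L. Zhang, *Rigidity of Landau solution in the rotated self-similar class*, arXiv:2609.24261.

[T] T.-P. Tsai, *Lectures on Navier–Stokes Equations*, Grad. Stud. Math. 192, AMS, 2018.

[Z] S. Zhang, *On axisymmetric self-similar solutions to the MHD system*, arXiv:2510.21194.

[ZWW] S. Zhang, K. Wang, Y. Wang, *Point singularities of solutions to the stationary incompressible MHD equations*, arXiv:2504.09607.
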